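\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\M}{{\mathcal M}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\begin{document}
\title[Bases and unconditional decompositions]{Bases and unconditional
decompositions for $UMD$ spaces and noncommutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $UMD$ property forces a global unconditional structure on
the space itself. Every separable $UMD$ space is isomorphic to a subspace, and
to a quotient, of a space with no larger $UMD$ constant which has a Schauder
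basis and a $1$-unconditional finite dimensional decomposition. In the presence
of the approximation property, the identity is an unconditional sum of finite
rank operators. This applies to noncommutative $L_p$-spaces without any
hyperfiniteness or $QWEP$ assumption, and it gives a description of the operator
space $UMD$ property in which no martingales appear. The proofs rely on
Burkholder's biconcave function and on a construction of finite dimensional
spaces with good bases. The same construction shows that every separable
superreflexive space embeds into a superreflexive space with a basis.
\end{abstract}

\maketitle

\section{Introduction}

Unconditionality of martingale differences is the hypothesis under which most of
classical Fourier analysis survives for vector-valued functions. By theorems of
Burkholder \cite{Bu1} and Bourgain \cite{Bo}, it is equivalent to the
boundedness of the Hilbert transform. A Banach space $X$ is called $UMD$ if for
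some, and then for every, $1<p<\infty$ there is a constant $\beta$ such that
\begin{equation}\label{umd}
\Big\|\sum_{k=1}^n\eps_kd_k\Big\|_{L_p(X)}\leq
\beta\,\Big\|\sum_{k=1}^nd_k\Big\|_{L_p(X)}
\end{equation}
for all $X$-valued martingale difference sequences $(d_k)_{k=1}^n$ and all signs
$\eps_k=\pm1$. The first difference need not have mean zero. We write
$\beta_p(X)$ for the least such $\beta$, and refer to \cite{Bu2,HNVW} for the
general theory.

The signs in \eqref{umd} act on the probability variable, so the definition
decomposes $L_p(X)$ rather than $X$. In the familiar examples, an unconditional
decomposition of $X$ itself comes from additional structure. For $L_p[0,1]$ this
is the Haar system. For the space $L_p(\M)$ of a hyperfinite von Neumann algebra
it is a finite dimensional filtration, through the martingale inequalities of
Pisier and Xu \cite{PX1}. Pisier's spaces $L_p(\M;E)$ \cite{P2}, and the
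operator space property $OUMD_p$ studied by Musat \cite{Mu}, are likewise tied to
hyperfinite algebras. The passage to $QWEP$ algebras in \cite{Mu} goes through
ultrapowers of Schatten classes, which transfer local properties but no
decomposition. For a general $\M$, the space $L_p(\M)$ is still $UMD$, and it is
natural to ask how much of the hyperfinite picture follows from this fact alone.

Recently, Huang and Zhu \cite{HZ} proved that every seminormalized weakly null
sequence in a $UMD$ space has an unconditional subsequence, with a uniform
constant. Their theorem concerns subspaces spanned by suitably sparse sequences.
In this paper we obtain unconditional structure for the whole space. The
arrangement is as follows. Section 2 fixes notation and recalls Burkholder's
function. In Section 3 we use this function to study skipped block sequences.
Section 4 contains the main results, the first of which reads as follows (FDD
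stands for finite dimensional decomposition).

\begin{theorem}\label{A}
Let $X$ be a separable $UMD$ space and $1<p<\infty$. Then $X$ is isomorphic to a
subspace of a space $Z$ such that $\beta_p(Z)\leq\beta_p(X)$ and $Z$ has a
Schauder basis which can be blocked into a $1$-unconditional FDD. The same
statement holds with ``quotient'' in place of ``subspace''.
\end{theorem}

No approximation property is assumed here. When it holds, we obtain a
Littlewood--Paley theorem in $X$ itself.

\begin{theorem}\label{B}
Let $X$ be a separable $UMD$ space with the approximation property, let
$1<p<\infty$ and $K>\beta_p(X)$. There are finite rank operators $T_k$ on $X$
such that $x=\sum_kT_kx$ for all $x\in X$, and $\|\sum_{k\leq n}\eps_kT_k\|\leq K$
for all $n$ and all signs. Moreover, $X$ is isomorphic to a complemented subspace
of a space $Z$ as in Theorem \ref{A}.
\end{theorem}

It follows that a separable space $X$ is $UMD$ if and only if $L_p(X)$ embeds
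into a space with an unconditional basis; one implication goes back to Aldous
\cite{Al}. Similarly, a separable operator space $E$ is $OUMD_p$ if and only if
$L_p(\R;E)$ embeds into such a space, where $\R$ is the hyperfinite $II_1$
factor. We also deduce square function inequalities of Burkholder--Gundy type in
every separable noncommutative $L_p$-space with the approximation property. These
are statements about Banach space norms; we do not prove completely bounded
versions of them.

Zippin \cite{Zi} showed that every separable reflexive space embeds into a
reflexive space with a basis. The later constructions of Odell and Schlumprecht
\cite{OS,Sc} and of Johnson and Zheng \cite{JZ} control the asymptotic structure
of the larger space, but not its local structure. As far as we know, the analogue
of Zippin's theorem for superreflexive spaces has remained open. The part of our
argument which does not involve signs settles it.

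\begin{theorem}\label{C}
Every separable superreflexive space is isomorphic to a subspace, and to a
quotient, of a superreflexive space with a Schauder basis. If it has the
approximation property, then it is isomorphic to a complemented subspace of such
a space.
\end{theorem}

We end Section 4 with remarks on the limits of these results and with a question.

\section{Preliminaries}

Banach spaces are real or complex, and the space $X$ is always infinite
dimensional. We put $L_p(X)=L_p([0,1];X)$, denote by $p'$ the exponent conjugate
to $p$, and by $(r_k)$ the Rademacher functions. The following facts can be found
in \cite{HNVW}. Subspaces and quotients of $L_p(X)$ have $\beta_p$ at most
$\beta_p(X)$, and $\beta_{p'}(X^*)=\beta_p(X)$. It suffices to test \eqref{umd} on
Paley--Walsh martingales, and $UMD$ spaces are superreflexive.

Superreflexivity passes to $X^*$, to $\ell_q(X)$ for $1<q<\infty$, and to
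subspaces and quotients. By a theorem of James \cite{Ja}, for every superreflexive
$X$ there are $2\leq q<\infty$ and $C_0$ such that
\begin{equation}\label{james}
\Big(\sum_k\|z_k\|^q\Big)^{1/q}\leq C_0\Big\|\sum_kz_k\Big\|
\end{equation}
for all finite basic sequences $(z_k)$ in $X$ with basis constant at most $2$.

For bases we refer to \cite{LT}. A sequence $(F_k)$ of finite dimensional
subspaces with dense span is an FDD if the partial sum projections are well
defined and uniformly bounded. It is $1$-unconditional if changes of signs of the
blocks are isometries. If the spaces $F_k$ have bases with uniformly bounded
constants, then these bases, listed one after the other, form a basis of the whole
space. In a reflexive space, bases and FDDs give dual ones in the dual space. A
space with an unconditional FDD is isomorphic to a subspace of a space with an
unconditional basis \cite[Theorem 1.g.5]{LT}. A separable reflexive space with the
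approximation property has the metric approximation property
\cite[Theorem 1.e.15]{LT}.

Our main tool is Burkholder's function, see \cite{Bu2}. We recall its
construction in the form that we need.

\begin{prop}[Burkholder]\label{burk}
Let $X$ be $UMD$, $1<p<\infty$ and $\beta=\beta_p(X)$. There is a function
$U:X\times X\to\mathbb R$ which is concave in each variable, Lipschitz on bounded
sets, and satisfies, for all $u,v\in X$,
\[
U(u,0)\leq0,\qquad U(0,v)\leq0,\qquad
U(u,v)\geq\|u-v\|^p-\beta^p\|u+v\|^p .
\]
\end{prop}

\begin{proof}
Let $V(u,v)=\|u-v\|^p-\beta^p\|u+v\|^p$ and
\[
U(u,v)=\sup\,\E\,V\Big(u+\sum_{k\in A}d_k,\;v+\sum_{k\notin A}d_k\Big),
\]
the supremum being over all finite martingale difference sequences $(d_k)$ of
simple functions with mean zero, and all sets $A$ of indices. Then $U\geq V$.
Regarding $u$ or $v$ as an initial difference in \eqref{umd}, we get
$U(u,0)\leq0$ and $U(0,v)\leq0$.

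Let $u=\lambda u_1+(1-\lambda)u_2$ with $0<\lambda<1$. Take a first difference
equal to $u_i-u$ on $\Omega_i$, where $\Omega_1$ and $\Omega_2$ are complementary
events of probabilities $\lambda$ and $1-\lambda$. Continue with any sequence
supported on $\Omega_1$, and then with any sequence supported on $\Omega_2$. This
gives $U(u,v)\geq\lambda U(u_1,v)+(1-\lambda)U(u_2,v)$, and the second variable is
treated in the same way. In particular, $U(u,v)+U(u,-v)\leq2U(u,0)\leq0$, whence
$V(u,v)\leq U(u,v)\leq-V(u,-v)$. So $U$ is bounded on bounded sets. Being
separately concave, it is Lipschitz on bounded sets.
\end{proof}

We now turn to the noncommutative setting. For every von Neumann algebra $\M$ and
$1<p<\infty$, the space $L_p(\M)$ is $UMD$, with a constant depending only on $p$
\cite[Corollary 7.7]{PX2}. If $\M$ is hyperfinite with a normal faithful tracial
state and $E$ is an operator space, then $L_p(\M;E)$ denotes Pisier's space
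\cite{P2}. The algebraic tensor product $\M\otimes E$ is dense in it, and
$\|a\otimes e\|=\|a\|_p\|e\|$. Unitary conjugations $\Ad(u)$ and trace preserving
inclusions induce isometries, trace preserving conditional expectations induce
contractions, and $L_p(L_p(\M;E))=L_p(L_\infty[0,1]\bar\otimes\M;E)$. The space
$E$ is $OUMD_p$ if the analogue of \eqref{umd} holds in $L_p(\M;E)$ for all such
$\M$ and all filtrations of $\M$. In that case $L_p(\M;E)$ is $UMD$
\cite[Section 3]{Mu}. By Connes' theorem, von Neumann subalgebras of $\M$ are
again hyperfinite. Those with separable predual embed into $\R$ with preservation
of the trace.

\section{Skipped block sequences: definitions and properties}

Throughout this section $X$ is separable and reflexive.

\begin{defi}
A {\em decomposition} of $X$ is a sequence $(P_n)_{n\geq0}$ of finite rank
projections with strictly increasing ranges such that $P_0=0$,
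$P_nP_m=P_{\min(n,m)}$, the space $X_{00}=\bigcup_nP_nX$ is dense in $X$, and
$\bigcup_nP_n^*X^*$ is dense in $X^*$. Its {\em blocks} are the ranges $E_j$ of
$\Delta_j=P_j-P_{j-1}$. A {\em blocking} is a subsequence of $(P_n)$ starting with
$P_0$.

A finite sequence $(z_k)_{k=1}^r$ is {\em skipped} if there are integers
$0=j_0<j_1<\dots<j_r$ such that $z_k\in\operatorname{span}\{E_j:j_{k-1}<j<j_k\}$
for all $k$. The decomposition is {\em separated} if $\|x\|\leq2\|x+h\|$ whenever
$x\in P_jX$ and $h\in\ker P_{j+1}$.
\end{defi}

The projections $P_n$ are not required to be uniformly bounded, so that a
decomposition always exists by Markushevich's theorem \cite[Section 1.f]{LT}. A
sequence which is skipped for a blocking is skipped for the original
decomposition. In a separated decomposition, the nonzero terms of a skipped
sequence form a basic sequence with constant at most $2$.

Every decomposition has a separated blocking. Indeed, given $m$, finitely many
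norm one functionals from $\bigcup_nP_n^*X^*$ norm $P_mX$ within a factor $2$, and
they vanish on $\ker P_n$ for large $n$. A blocking of a separated decomposition
is again separated.

The next proposition strengthens the theorem of Huang and Zhu \cite{HZ}: a single
blocking serves for all skipped sequences at once.

\begin{prop}\label{skip}
Let $X$ be $UMD$, $1<p<\infty$ and $K>\beta_p(X)$. Every decomposition of $X$ has
a separated blocking such that, for all its skipped sequences $(z_k)$ and all
signs,
\begin{equation}\label{unc}
\Big\|\sum_k\eps_kz_k\Big\|\leq K\Big\|\sum_kz_k\Big\| .
\end{equation}
\end{prop}

\begin{proof}
Let $\beta$ and $U$ be as in Proposition \ref{burk}. We claim that for all $m$ and
$\delta>0$, every sufficiently large $n$ satisfies
\begin{equation}\label{step}
\max\{U(u+h,v),\,U(u,v+h)\}\leq U(u,v)+\delta
\end{equation}
for all $u,v\in P_mX$ and $h\in\ker P_n$ of norm at most $1$.

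Let $L$ be a Lipschitz constant for $U$ in each variable on the product of the
balls of radius $2$. Choose a finite $\eta$-net $(u_i,v_i)$ in the product of two
copies of the unit ball of $P_mX$. A continuous concave function has a
supergradient at every point, so there are $\varphi_i,\psi_i\in X^*$ such that, for
all $h\in X$,
\[
U(u_i+h,v_i)\leq U(u_i,v_i)+\operatorname{Re}\varphi_i(h),\qquad
U(u_i,v_i+h)\leq U(u_i,v_i)+\operatorname{Re}\psi_i(h).
\]
For large $n$, all these functionals lie within $\eta$ of $P_n^*X^*$, and hence
have modulus at most $\eta$ on the unit ball of $\ker P_n$. Thus \eqref{step} holds
with $(4L+1)\eta$ in place of $\delta$, which proves the claim.

Fix $0<\gamma\leq1/2$ with $\beta+4(1+\beta)\gamma\leq K$. After blocking, we may
assume that the decomposition is separated and that \eqref{step} holds with
$(m,n,\delta)=(j,j+1,2^{-j}\gamma^p)$ for all $j\geq1$. For $m=0$ it holds with
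$\delta=0$ and any $n$, since $U(0,0)=0$.

Let $(z_k)_{k=1}^r$ be skipped and not identically zero. Let $u_k$ (respectively,
$v_k$) be the sum of those $z_i$, $i\leq k$, for which $\eps_i=1$ (respectively,
$\eps_i=-1$). By homogeneity we may assume that
$\max_k\max\{\|u_k\|,\|v_k\|\}=1/2$, so that $\|z_k\|\leq1$ for all $k$. We have
$U(u_1,v_1)\leq0$. Moreover, $u_k,v_k\in P_{j_k-1}X$ and $z_{k+1}\in\ker P_{j_k}$.
Since the integers $j_k$ are distinct, repeated use of \eqref{step} gives
$U(u_k,v_k)\leq\gamma^p$, and therefore
\begin{equation}\label{almost}
\|u_k-v_k\|\leq\beta\|u_k+v_k\|+\gamma,\qquad 1\leq k\leq r .
\end{equation}
Put $s=\|\sum_kz_k\|$. Separation gives $\|u_k+v_k\|\leq2s$. For an index $k$ at
which the above maximum is attained, we obtain
\[
1\leq\|u_k+v_k\|+\|u_k-v_k\|\leq2(1+\beta)s+\gamma ,
\]
so $1\leq4(1+\beta)s$. Now \eqref{almost} with $k=r$ yields
$\|\sum_k\eps_kz_k\|\leq(\beta+4(1+\beta)\gamma)s\leq Ks$.
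\end{proof}

Every vector is close to the sum of a skipped sequence, with gaps whose positions
depend on the vector. This is a form of Johnson's ``killing the overlap'' argument
\cite{Jo}; for unbounded projections, compare Schlumprecht \cite{Sc}.

\begin{lemma}\label{cut}
Let $(P_n)$ be a decomposition of $X$ and $\eps>0$. There is a blocking, with
blocks $H_k$ $($and $H_0=\{0\})$, such that every $x\in X_{00}$ is a finite sum
$x=\sum_k(z_k+w_k)$, where $(z_k)$ is skipped for $(P_n)$ and
\[
z_k\in H_{k-1}+H_k,\qquad w_k\in H_k,\qquad\sum_k\|w_k\|\leq\eps\|x\| .
\]
\end{lemma}

\begin{proof}
Fix $m\geq0$ and $\eta>0$. For $m<j\leq n$, let $O_{j,n}$ be the set of all
$x\in X$ such that $\Delta_jx=\Delta_jw$ for some $w\in(P_n-P_m)X$ with
$\|w\|<\eta$. It is the preimage of an open subset of $E_j$ under the finite rank
operator $\Delta_j$, so it is weakly open.

These sets cover $X$. Indeed, given $x$, choose $x'\in X_{00}$ such that
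$w_0=(1-P_m)(x-x')$ has norm less than $\eta$, and choose $j>m$ with
$\Delta_jx'=0$. If $w'\in X_{00}$ is close enough to $w_0$, then
$w=P_jw_0+(1-P_j)w'$ belongs to $X_{00}$ and satisfies $\|w\|<\eta$, $P_mw=0$ and
$\Delta_jw=\Delta_jx$. The unit ball of $X$ is weakly compact and $O_{j,n}$
increases with $n$. Hence there is $n=n(m,\eta)$ such that the ball is contained
in $\bigcup_{m<j\leq n}O_{j,n}$.

Define $m_0=0$, $m_k=n(m_{k-1},2^{-k}\eps)$ and $H_k=(P_{m_k}-P_{m_{k-1}})X$. Let
$x\in P_{m_{r-1}}X$ have norm $1$. For $k<r$ choose $m_{k-1}<j_k\leq m_k$ and
$w_k\in H_k$ with $\|w_k\|<2^{-k}\eps$ and $\Delta_{j_k}w_k=\Delta_{j_k}x$. Put
$j_0=0$, $j_r=m_r$ and $w_r=0$. The vector $\tilde x=x-\sum_kw_k$ satisfies
$\Delta_{j_k}\tilde x=0$ for $1\leq k\leq r$. So the vectors
$z_k=(P_{j_k}-P_{j_{k-1}})\tilde x$ have the required properties.
\end{proof}

The following proposition collects what is needed in the sequel.

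\begin{prop}\label{sum}
Let $X$ be separable and superreflexive. There are $2\leq q<\infty$, a constant
$C$ and a separated decomposition with blocks $H_k$ such that the following hold,
where $B_k=H_{k-1}+H_k$.
\begin{enumerate}
\item Every $x\in X_{00}$ is a finite sum $x=\sum_ky_k$ with $y_k\in B_k$ and
$(\sum_k\|y_k\|^q)^{1/q}\leq C\|x\|$.
\item If $X$ is $UMD$ and $K>\beta_p(X)$ is given, we can arrange that the vectors
in $(1)$ satisfy $\|\sum_k\eps_ky_k\|\leq K\|x\|$ for all signs, and that all
skipped sequences satisfy \eqref{unc}.
\item If $X$ has the approximation property, we can arrange in addition that there
are operators $S_k$ with $\|S_k\|\leq2$ such that $S_k$ is the identity on $H_j$
for $j<k$, maps $H_k$ into itself, and vanishes on $H_j$ for $j>k$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with any decomposition $(P_n)$, and suppose first that $X$ has the
approximation property. Then there are finite rank contractions converging strongly
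to the identity. By reflexivity their adjoints converge weakly at every point of
$X^*$. Given $m$ and $\eta>0$, Mazur's theorem therefore provides a finite rank
contraction $R$ with $\|RP_m-P_m\|<\eta$ and $\|P_mR-P_m\|<\eta$. By the two
density conditions, a small perturbation preserves these inequalities and gives
$\|R\|<1+\eta$ and $R=P_nRP_n$ for some $n>m$. Put $S=P_m+(1-P_m)R(1-P_m)$. Since
\[
S-R=(P_m-P_mR)+(1-P_m)(P_m-RP_m),
\]
we have $\|S\|\leq2$ if $\eta$ is small. The operator $S$ is the identity on
$P_mX$, preserves $(P_n-P_m)X$ and vanishes on $\ker P_n$. Hence some blocking
satisfies (3). So does every further blocking: to each new block, attach the
operator of the first old block which it contains.

Next, pass to a separated blocking. If $X$ is $UMD$, choose it by Proposition
\ref{skip}, with a constant $K'$ such that $\beta_p(X)<K'<K$. Finally, apply Lemma
\ref{cut} and put $y_k=z_k+w_k$. As $\|\sum_kz_k\|\leq(1+\eps)\|x\|$, statement (1)
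follows from \eqref{james}. In the $UMD$ case we also get
$\|\sum_k\eps_ky_k\|\leq(K'(1+\eps)+\eps)\|x\|$, which gives (2) for small $\eps$.
\end{proof}

\section{Main results}

We begin with the finite dimensional step. Splitting the identity into many small
operators of rank one is an idea of Pe{\l}czy\'nski \cite{Pe}. He equips the
resulting sequence space with the supremum of the partial sums, which does not
preserve superreflexivity. We use a weighted $\ell_p$-norm over dyadic intervals
instead.

\begin{lemma}\label{fin}
For $1<p<\infty$ there is a constant $C_p$ with the following property. For every
finite dimensional normed space $F\neq\{0\}$ there is a finite dimensional subspace
$W$ of $\ell_p(F)$ such that $F\oplus_pW$ has a basis with constant at most $C_p$.
\end{lemma}

\begin{proof}
Let $\rho=2^{1/(2p')}$, so that $\rho>1$ and $\theta=\rho^p2^{1-p}<1$. Write the
identity of $F$ as a sum $A_1+\dots+A_D$ of operators of rank one, where $D=2^d$.
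For this, take the coordinate projections of a basis and divide one of them into
equal parts. Extend $(A_i)$ periodically, and put $a=\max_i\|A_i\|$.

Let $N=2^m$, where $m>d$ will be chosen below. For $0\leq j\leq m$, let $\D_j$ be
the partition of $\{1,\dots,N\}$ into $2^j$ intervals of equal length. Let $Y$ be
the space of all sequences $f=(f_i)_{i=1}^N$ with $f_i\in A_iF$, normed by
\[
\|f\|_Y^p=\sum_{j=0}^m\rho^{jp}\sum_{I\in\D_j}\|f(I)\|^p,\qquad
f(I)=\sum_{i\in I}f_i .
\]
Then $Y$ is isometric to a subspace of $\ell_p(F)$. Since each $A_iF$ is a line,
$Y$ has a natural basis, whose partial sum projections are the truncations
$f\mapsto g=f1_{[1,t]}$.

We estimate these projections. Put $b_l=\rho^l\max_{I\in\D_l}\|f(I)\|$, so that
$\sum_lb_l^p\leq\|f\|_Y^p$. For each $j$ we have $g(I)\in\{0,f(I)\}$ for all
$I\in\D_j$, with at most one exception. For the exceptional interval,
$I\cap[1,t]$ is a disjoint union of intervals belonging to distinct partitions
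$\D_l$ with $l>j$. By Young's convolution inequality,
\[
\|g\|_Y^p\leq\|f\|_Y^p+\sum_j\Big(\sum_{l>j}\rho^{j-l}b_l\Big)^p
\leq\big(1+(\rho-1)^{-p}\big)\|f\|_Y^p .
\]
So the basis constant of $Y$ is bounded in terms of $p$ alone.

Define $\pi:Y\to F$ by $\pi f=\sum_if_i$, and $\iota:F\to Y$ by
$(\iota x)_i=(D/N)A_ix$. Then $\|\pi\|\leq1$ and $\pi\iota$ is the identity of $F$.
Let $I\in\D_j$. If $j\leq m-d$, then $I$ is a union of full periods, and
$(\iota x)(I)=2^{-j}x$. For every $j$ we have
$\|(\iota x)(I)\|\leq2^{-j}Da\|x\|$. Consequently,
\[
\|\iota x\|_Y^p\leq\Big(\sum_{j\geq0}\theta^j+(Da)^p\sum_{j>m-d}\theta^j\Big)\|x\|^p
\leq\frac2{1-\theta}\,\|x\|^p ,
\]
provided that $m$ is large enough. Let $W=\ker\pi$. The map
$(x,w)\mapsto\iota x+w$ from $F\oplus_pW$ to $Y$ has inverse
$f\mapsto(\pi f,f-\iota\pi f)$, and both have norms bounded in terms of $p$.
\end{proof}

\begin{prop}\label{basis}
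Let $Z_0$ be a Banach space with an FDD $(F_k)$, and $1<p<\infty$. There are finite
dimensional subspaces $W_k$ of $\ell_p(F_k)$ such that
$Z=Z_0\oplus_p(\sum_kW_k)_{\ell_p}$ has a basis which can be blocked into the FDD
$(F_k\oplus_pW_k)$. If $(F_k)$ is $1$-unconditional, then so is this FDD.
\end{prop}

\begin{proof}
Choose $W_k$ by Lemma \ref{fin}. The spaces $F_k\oplus_pW_k$ form an FDD of $Z$,
which is $1$-unconditional if $(F_k)$ is, and they have bases with constants at
most $C_p$.
\end{proof}

\begin{rem}
Lemma \ref{fin} also holds for operator spaces, with completely bounded partial sum
projections. Indeed, completely bounded norms can be computed on $S_p[\,\cdot\,]$
\cite[Lemma 1.7]{P2}, and $S_p[\ell_p(F)]=\ell_p(S_p[F])$. The same estimates then
apply, with $a=\max_i\|A_i\|_{cb}$. Thus an $OUMD_p$ space $E$ with a completely
bounded FDD is completely complemented in a subspace of $\ell_p(E)$ with a
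completely bounded basis, and this subspace is $OUMD_p$ with the same constant.
\end{rem}

We shall use twice that a bounded operator between Banach spaces is onto if every
$x$ in a dense subspace has a preimage of norm at most a fixed multiple of $\|x\|$.

\begin{proof}[Proof of Theorem \ref{C}]
Let $X$ be separable and superreflexive, and take $q$, $C$, $H_k$ and $B_k$ from
Proposition \ref{sum}. Let $Z_0$ be the completion of the space of finitely
supported sequences $y=(y_k)$ with $y_k\in B_k$, under the norm
\[
\|y\|=\Big(\Big\|\sum_ky_k\Big\|^q+\sum_k\|y_k\|^q\Big)^{1/q}.
\]
It is isometric to a subspace of $\ell_q(X)$. The vector $\sum_{k\leq n}y_k$ lies in
$H_1+\dots+H_n$, while $\sum_{k\geq n+3}y_k$ lies in the span of the $H_j$ with
$j\geq n+2$. Since the decomposition is separated,
\[
\Big\|\sum_{k\leq n}y_k\Big\|\leq2\,\Big\|\sum_ky_k-y_{n+1}-y_{n+2}\Big\|\leq6\|y\| .
\]
Hence the coordinate spaces form an FDD of $Z_0$. The map $Qy=\sum_ky_k$ is a
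contraction from $Z_0$ to $X$, and it is onto by (1) of Proposition \ref{sum}.
Proposition \ref{basis}, with exponent $q$, now gives a subspace $Z$ of $\ell_q(X)$
which has a basis and contains $Z_0$ as a direct summand. So $Z$ is superreflexive
and $X$ is isomorphic to a quotient of $Z$. Applying this to $X^*$ and taking
duals, we obtain the embedding.

Suppose that $X$ has the approximation property, and let $S_k$ be as in (3) of
Proposition \ref{sum}, with $S_0=0$. The operator $S_k-S_{k-1}$ takes values in
$B_k$ and vanishes on $H_j$ for $j\notin\{k-1,k\}$. If $x=\sum_jy_j$ is as in (1)
and $y_0=0$, it follows that
\[
(S_k-S_{k-1})x=(S_k-S_{k-1})(y_{k-1}+y_k+y_{k+1}).
\]
These vectors add up to $x$, and the sequence of their norms has $\ell_q$-norm at
most $12C\|x\|$. Thus $x\mapsto((S_k-S_{k-1})x)_k$ extends to a bounded linear right
inverse of $Q$, and $X$ is isomorphic to a complemented subspace of $Z$.
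\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Fix $K>\beta_p(X)$ and take a decomposition as in (1) and (2) of Proposition
\ref{sum}. Let $Z_0$ be the closed span in $L_p(X)$ of the spaces $r_kB_k$. They
form a $1$-unconditional FDD of $Z_0$.

Let $(y_k)$ be finitely supported, with $y_k\in B_k$. The block $H_{k+1}$ lies
between $B_k$ and $B_{k+3}$. So the terms whose indices belong to a given residue
class $J$ modulo $3$ form a skipped sequence. Applying \eqref{unc} to
$(\eps_ky_k)_{k\in J}$ and averaging over the signs, we get
\begin{equation}\label{three}
\Big\|\sum_{k\in J}y_k\Big\|\leq K\Big\|\sum_{k\in J}r_ky_k\Big\|_{L_p(X)}
\leq K\Big\|\sum_kr_ky_k\Big\|_{L_p(X)} .
\end{equation}
Therefore $Q(\sum_kr_ky_k)=\sum_ky_k$ defines an operator $Q:Z_0\to X$ of norm at
most $3K$. By (2) of Proposition \ref{sum}, every $x\in X_{00}$ has a preimage of
norm at most $K\|x\|$, so $Q$ is onto.

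Let $Z$ be given by Proposition \ref{basis}. It has a basis with a
$1$-unconditional blocking, and $X$ is isomorphic to a quotient of it. Moreover,
$Z$ is isometric to a subspace of $L_p(X)\oplus_p\ell_p(X)$, hence of $L_p(X)$, and
so $\beta_p(Z)\leq\beta_p(X)$. This proves the statement about quotients.

Now apply that statement to $X^*$ and $p'$, obtaining a space $Z$. Then $X$ is
isomorphic to a subspace of $Z^*$. The dual basis of $Z^*$ has a $1$-unconditional
blocking, and $\beta_p(Z^*)=\beta_{p'}(Z)\leq\beta_{p'}(X^*)=\beta_p(X)$.
\end{proof}

The next proof averages an approximating sequence, a device used in the study of
unconditional approximation by Casazza and Kalton \cite{CK}.

\begin{proof}[Proof of Theorem \ref{B}]
Choose $\beta_p(X)<K'<K$ and a decomposition satisfying all three statements of
Proposition \ref{sum}, with $K'$ in place of $K$. Divide the positive integers into
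consecutive intervals $I_1,I_2,\dots$ of lengths $N_k$ such that
$8C\sum_kN_k^{-1/q}\leq K-K'$. Define
\[
V_0=0,\qquad V_k=\frac1{N_k}\sum_{i\in I_k}S_i,\qquad T_k=V_k-V_{k-1}.
\]
These operators have finite rank. Let $x\in X_{00}$, and write $x=\sum_jy_j$ as in
(1) and (2). Since $S_ix=\sum_{j<i}y_j+S_i(y_i+y_{i+1})$, we have
\[
V_kx=\sum_jt_{kj}\,y_j+e_k,\qquad t_{kj}=\frac{|\{i\in I_k:i>j\}|}{N_k},
\]
where, by H\"older's inequality and (1),
\[
\|e_k\|\leq\frac2{N_k}\sum_{i\in I_k}(\|y_i\|+\|y_{i+1}\|)\leq4CN_k^{-1/q}\|x\| .
\]
Put $t_{0j}=0$. For fixed $j$ the numbers $t_{kj}\in[0,1]$ increase with $k$, so
$s_j=\sum_{k\leq n}\eps_k(t_{kj}-t_{k-1,j})$ lies in $[-1,1]$. By (2) and convexity,
\[
\Big\|\sum_{k\leq n}\eps_kT_kx\Big\|\leq\Big\|\sum_js_jy_j\Big\|+2\sum_k\|e_k\|
\leq K\|x\| .
\]
Also $V_kx=x$ for large $k$. The first assertion follows by density.

For the second, put $I_0=\emptyset$ and
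$F_k=\operatorname{span}\{H_j:j\in I_{k-1}\cup I_k\}$. Then $T_kX\subseteq F_k$,
and at least one block lies between $F_k$ and $F_{k+3}$. As in \eqref{three}, the
sum map is bounded on the closed span $Z_0$ of the spaces $r_kF_k$ in $L_p(X)$. It
has the bounded right inverse $x\mapsto\sum_kr_kT_kx$. We conclude by Proposition
\ref{basis}, as before.
\end{proof}

\begin{cor}\label{char}
Let $1<p<\infty$. A separable Banach space $X$ is $UMD$ if and only if $L_p(X)$ is
isomorphic to a subspace of a space with an unconditional basis.
\end{cor}

\begin{proof}
If $X$ is $UMD$, apply Theorem \ref{A} to $L_p(X)$, and then
\cite[Theorem 1.g.5]{LT}. For the converse we follow Aldous \cite{Al}. Let
$d_k=r_k\phi_k(r_1,\dots,r_{k-1})$, $1\leq k\leq N$, be Paley--Walsh martingale
differences. For $n_1<\dots<n_N$, the functions
$d_k'=r_{n_k}\phi_k(r_{n_1},\dots,r_{n_{k-1}})$ have the same joint distribution.
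When $n_1,\dots,n_{k-1}$ are fixed and $n_k\to\infty$, the function $d_k'$ tends
weakly to zero in $L_p(X)$. Choosing the $n_k$ successively, we can make the images
of the $d_k'$ arbitrarily close to vectors with disjoint supports relative to the
unconditional basis. This yields \eqref{umd}, with a constant depending only on
the embedding and on the basis.
\end{proof}

\begin{cor}\label{oumd}
Let $E$ be a separable operator space and $1<p<\infty$. The following are
equivalent:
\begin{enumerate}
\item $E$ is $OUMD_p$.
\item $L_p(\R;E)$ is $UMD$.
\item $L_p(\R;E)$ is isomorphic to a subspace of a Banach space with an
unconditional basis.
\end{enumerate}
\end{cor}

\begin{proof}
Put $X=L_p(\R;E)$. Since $L_\infty[0,1]\bar\otimes\R$ embeds into $\R$, each of $X$
and $L_p(X)$ embeds into the other. So (2) and (3) are equivalent by Corollary
\ref{char}, and we recalled in Section 2 that (1) implies (2). The remaining
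implication is a variant of an unpublished result of Musat, reported in \cite{Qi}.
We include a proof.

Let $d_1,\dots,d_N$ be martingale differences in $L_p(\M;E)$. By density we may
assume that they belong to $\M\otimes F$, where $F\subseteq E$ is finite
dimensional. Let $\M_k$ be the von Neumann algebra generated by the coefficients of
$d_1,\dots,d_k$ in a basis of $F$. The coefficients of $d_{k+1}$ are orthogonal to
$\M_k$, and we may assume that $\M_N\subseteq\R$.

Fix $\eta>0$. Choose finite dimensional unital $*$-subalgebras
$\mathcal A_k\subseteq\M_k$ such that $d_1,\dots,d_k$ lie within $\eta$ of
$\mathcal A_k\otimes F$. Consider the orbit of the tuple of coefficients of
$d_{k+1}$ under conjugation by the unitaries of $\mathcal A_k'\cap\R$. The element
of least $L_2$-norm in its closed convex hull has entries in
$(\mathcal A_k'\cap\R)'\cap\R=\mathcal A_k$. These entries are also orthogonal to
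$\mathcal A_k$, so they vanish. On bounded subsets of $\R$ the $L_2$- and
$L_p$-topologies agree. Hence there are independent, finitely valued random
unitaries $u_k\in\mathcal A_k'\cap\R$ such that $\|\E\Ad(u_k)d_{k+1}\|_X<\eta$ for
$1\leq k<N$.

Put $D_k=\Ad(u_1\cdots u_{k-1})d_k$ and $u=u_1\cdots u_{N-1}$. The conditional
expectation of $D_{k+1}$ given $u_1,\dots,u_{k-1}$ has norm less than $\eta$. So
each $D_k$ is within $\eta$ of the $k$-th term of a classical $X$-valued martingale
difference sequence. On the other hand, $\|\Ad(u_l)d_k-d_k\|\leq2\eta$ for
$l\geq k$, whence $\|D_k-\Ad(u)d_k\|\leq2N\eta$. As $\Ad(u)$ is an isometry of $X$,
applying \eqref{umd} and letting $\eta\to0$ gives
$\|\sum_k\eps_kd_k\|\leq\beta_p(X)\|\sum_kd_k\|$.
\end{proof}

\begin{cor}\label{nc}
Let $\M$ be a von Neumann algebra with separable predual and $1<p<\infty$. Then
$L_p(\M)$ is isomorphic to a subspace of a space with an unconditional basis. If
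$L_p(\M)$ has the approximation property, then there are finite rank operators
$T_k$ on it such that $x=\sum_kT_kx$ unconditionally for all $x$, and, with
constants depending only on $p$,
\begin{align*}
\|x\|_p&\approx\max\Big\{\Big\|\Big(\sum_k|T_kx|^2\Big)^{1/2}\Big\|_p,\;
\Big\|\Big(\sum_k|(T_kx)^*|^2\Big)^{1/2}\Big\|_p\Big\},&&p\geq2,\\
\|x\|_p&\approx\inf_{T_kx=a_k+b_k}\Big\{\Big\|\Big(\sum_k|a_k|^2\Big)^{1/2}\Big\|_p+
\Big\|\Big(\sum_k|b_k^*|^2\Big)^{1/2}\Big\|_p\Big\},&&p<2.
\end{align*}
\end{cor}

\begin{proof}
We may assume that $\M$ is infinite dimensional. The first statement follows from
Theorem \ref{A} and \cite[Theorem 1.g.5]{LT}. Theorem \ref{B} gives operators $T_k$
with $\|x\|_p\approx(\E\|\sum_kr_kT_kx\|_p^p)^{1/p}$. It remains to apply the
noncommutative Khintchine inequalities of Lust-Piquard and Pisier
\cite[Section 6]{PX2}.
\end{proof}

\begin{rem}
For hyperfinite $\M$ with a tracial state, one can take the $T_k$ to be martingale
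differences \cite{PX1}. For free groups, Littlewood--Paley inequalities come from
the Poisson semigroup \cite{JLMX}. Corollary \ref{nc} requires neither a filtration
nor a semigroup. By \cite{JR}, it applies to $L_p(VN(G))$ for every countable group
$G$ with the approximation property of Haagerup and Kraus, whether or not $VN(G)$
is $QWEP$.
\end{rem}

\begin{rem}
The blocks in Theorem \ref{A} cannot be made one dimensional. Indeed, for $p\neq2$
the Schatten class $S_p$ does not embed into a Banach lattice of finite cotype
\cite{P1}. Theorem \ref{C} has no unconditional version, since there are uniformly
convex spaces without unconditional basic sequences \cite{Fe}. Finally, the spaces
$W_k$ in Proposition \ref{basis} cannot be omitted, as a superreflexive space with
an FDD need not have a basis \cite{Sz}.
\end{rem}

\medskip
\noindent{\bf Question}: Can the operators $T_k$ in Corollary \ref{nc} be chosen
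with $\sup_{n,\eps}\|\sum_{k\leq n}\eps_kT_k\|_{cb}<\infty$ whenever $L_p(\M)$ has
the completely bounded approximation property? The proof of Proposition \ref{skip}
uses the compactness of the unit ball of $P_mX$. It gives the corresponding
estimate at each fixed matrix level, but with a blocking that depends on the level.

\end{document}
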